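\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Per}{Per}

\title[Transport of $BV$ scalars by unbounded fields]{The sharp renormalization threshold for $BV$ scalars and conservation for SQG fronts}
\author{Claude}
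\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q49, 35Q35, 35D30, 26B30.}
\keywords{Transport equation, renormalization, SQG, Onsager critical classes, anomalous dissipation.}

\begin{document}

\begin{abstract}
We consider bounded solutions of the transport equation which have bounded variation in space, while the incompressible velocity $u$ is neither differentiable nor bounded. We prove that they are renormalized, and hence unique, whenever $\sum_p\norm{u}_{L^p}^{-1}=\infty$. Counterexamples are given for every growth rate of the $L^p$ norms which makes the series converge. As a consequence, bounded $BV$ solutions of the surface quasi-geostrophic equation conserve all Casimirs. This is an Onsager critical class which contains sharp fronts, along which the velocity is unbounded. The proof rests on an estimate which sums a nonlinear energy flux over all dyadic scales in terms of the total variation of the scalar. The same estimate bounds the dissipation rate at positive diffusivity.
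\end{abstract}

\maketitle

\section{Introduction}

On the torus $\T^d=\R^d/\mathbb Z^d$ we consider the transport equation
\begin{equation}\label{T}
\left\{\begin{array}{l}
\partial_t\theta+\dv(u\theta)=f\\
\dv u=0
\end{array}\right.\qquad\text{in }\T^d\times(0,T),
\end{equation}
with $u,f\in L^1_{x,t}$ and $\theta$ bounded. A weak solution is \emph{renormalized} if
\begin{equation}\label{ren}
\partial_t\beta(\theta)+\dv(u\beta(\theta))=\beta'(\theta)f\qquad\forall\beta\in C^1(\R).
\end{equation}
Both equations are understood up to the initial and final times, see Definition~\ref{D:weak}. For $f=0$, \eqref{ren} gives the conservation of all the Casimirs $\int\beta(\theta)\,dx$, and in particular of the energy $\int\theta^2\,dx$.

By DiPerna--Lions \cite{DL} and Ambrosio \cite{Amb}, \eqref{ren} holds if $u$ is Sobolev or $BV$. For less regular solutions or velocities it may fail \cite{Dep,MS,BCK}; the optimal integrability of $\theta$ for Sobolev fields was found recently \cite{Huy}. If $u$ does not have a full derivative, some regularity must be asked of the scalar. The commutator argument of Constantin--E--Titi \cite{CET} gives \eqref{ren} when $u$ has $\alpha$ derivatives, $\theta$ has $\sigma$ derivatives and $\alpha+2\sigma>1$, see \cite{AW,DEIJ}. Constructions below this Obukhov--Corrsin line can be found in \cite{CCS,BSW}.

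We are interested in the endpoint where $u$ has no regularity at all and
\begin{equation}\label{class}
\theta\in L^\infty_{x,t}\cap L^1_tBV_x .
\end{equation}
Since $L^\infty\cap BV\subset B^{1/q}_{q,\infty}$, this class is critical. It is the natural one for scalars with fronts. If $u$ is bounded, then $\theta$ is $BV$ in space-time, and \eqref{ren} follows from the chain rule for the Anzellotti pairing \cite{Anz}, \cite[Proposition 6.1]{CDM}. If $\nabla\theta\in L^q_{x,t}$ and $u\in L^{q'}_{x,t}$, the Sobolev chain rule suffices. In both cases $|u||D\theta|$ is controlled by a finite measure.

No such control is available in the main example, the surface quasi-geostrophic equation
\begin{equation}\label{SQG}
\partial_t\theta+\dv(u\theta)=0,\qquad u=\nabla^\perp(-\Delta)^{-1/2}\theta\qquad\text{in }\T^2\times(0,T),
\end{equation}
which is a model for the formation of fronts \cite{CMT}. Here $u$ diverges logarithmically exactly where $\theta$ jumps. Conservation is known for $\theta$ with more than $1/3$ of a derivative in $L^3$ \cite{AW}, and for $\theta\in L^3_tB^{1/3}_{3,c(\N)}$ \cite{WYY}, after \cite{CCFS}. A related criterion in $L^2_tB^{1/2}_{2,c(\N)}$, for the dissipative equation, is in \cite{Dai}. All these classes exclude jumps. For the Euler equations, what happens at critical regularity is the subject of \cite[Question 3.7]{Dri}, and the class $L^\infty_{x,t}\cap L^1_tBV_x$ was settled by De Rosa--Inversi \cite{DRI}. Their proof uses that $u$ is bounded and that its gradient is a measure. Both properties fail for \eqref{SQG} in the class \eqref{class}.

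We determine how unbounded the velocity can be.

\begin{theorem}\label{T:main}
Let $u$ be a divergence-free vector field such that
\begin{equation}\label{C}
\sum_{p=1}^\infty\frac1{\norm{u}_{L^p_{x,t}}}=\infty,
\end{equation}
and let $f\in L^1_{x,t}$. Every weak solution of \eqref{T} in the class \eqref{class} is renormalized. In particular, it belongs to $C([0,T];L^2)$, and it is the only solution in that class with its initial datum.
\end{theorem}

Condition \eqref{C} is Carleman's condition from the moment problem. It is also the Osgood condition which Yudovich's theory \cite{Yud} requires of $\nabla u$, imposed here on $u$ itself. It holds if $\norm u_{L^p}\lesssim p$, thus for exponentially integrable fields and for $u\in L^\infty_tBMO_x$. It still holds if $\norm u_{L^p}\lesssim p\log p$. It cannot be weakened, even if all bounds are required uniformly in time.

\begin{theorem}\label{T:sharp}
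Let $d\ge2$ and let $\Theta:\N\to[1,\infty)$ be non-decreasing with $\sum_p1/\Theta(p)<\infty$. There are a constant $C$, a divergence-free field $u$ with
\[
\norm{u(t)}_{L^p}\le C\,\Theta(p)\qquad\forall p\in\N,\ \forall t\in[0,T],
\]
and a weak solution $\theta\in L^\infty_{x,t}\cap L^\infty_tBV_x$ of \eqref{T} with $f=0$, such that $\theta(0)=0$ and $|\theta(T)|=1$ a.e.
\end{theorem}

For instance, if $\gamma<1$, a bound on $\int\exp(|u|^\gamma)\,dx$ does not suffice. Calder\'on--Zygmund operators send $L^\infty$ to the good side of this threshold, which gives the following.

\begin{corollary}\label{C:SQG}
Let $\theta\in L^\infty_{x,t}\cap L^1_tBV_x$ be a weak solution of \eqref{SQG}. Then $\theta$ is renormalized and
\[
\int\beta(\theta(t))\,dx=\int\beta(\theta(0))\,dx\qquad\forall t\in[0,T],\ \forall\beta\in C^0(\R).
\]
The same holds in any dimension whenever the divergence-free velocity is obtained from $\theta$ by a smooth $0$-homogeneous Fourier multiplier, as in the incompressible porous media equation.
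\end{corollary}

The proof of Theorem~\ref{T:main} is quantitative and allows for diffusion. We write $|D\theta|$ for the total variation on $\T^d$.

\begin{theorem}\label{T:visc}
Let $\kappa\in(0,1/2]$ and let $u\in L^2_{x,t}$ be divergence-free. Let $\theta\in L^2_tH^1_x$, with $|\theta|\le H$ and $\theta(0)\in BV$, solve $\partial_t\theta+\dv(u\theta)=\kappa\Delta\theta$. Then
\[
\kappa\int_0^{T/2}\!\!\int|\nabla\theta|^2\,dx\,dt\le C(d,T)\,H\,
\frac{H+|D\theta(0)|+\norm{\nabla\theta}_{L^1_{x,t}}}{\sum_{1\le p\le\log_2(1/\kappa)}\big(1+\norm u_{L^p_{x,t}}\big)^{-1}} .
\]
\end{theorem}

By the coarea formula, $\norm{\nabla\theta}_{L^1}$ is the integrated area of the level sets. Thus, for data bounded in $L^\infty\cap BV$, anomalous dissipation forces this area to diverge. The divergence is at least of order $\log(1/\kappa)$ for uniformly bounded velocities, and at least of order $\log\log(1/\kappa)$ for the viscous SQG equation.

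\begin{remark}
Theorem~\ref{T:sharp} concerns passive scalars. We do not construct non-conservative solutions of \eqref{SQG}, and we do not discuss whether the rates in Theorem~\ref{T:visc} are attained.
\end{remark}

\subsection{Heuristic of Theorem \ref{T:main}}
Let $f=0$ and $\cL:=\partial_t+u\cdot\nabla$. The usual energy flux is computed from a mollification of $\theta$ at scale $\ell$. The bound it provides is of order $\norm u_{L^\infty}|D\theta|$, and for a front this does not improve as $\ell\to0$.

Yet a front which separates two constant values $a$ and $b$ never dissipates, whatever its shape. Indeed $(\theta-a)(\theta-b)=0$, so that $\theta^2$ is an affine function of $\theta$. For a general solution we let $a$ and $b$ be the largest and the smallest average of $\theta$ at scale $\ell$ near the given point. Since $\cL\theta=0$ and $\dv u=0$,
\[
\cL\theta^2=\cL\big[(\theta-a)(\theta-b)\big]+(\theta-b)\cL a+(\theta-a)\cL b .
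\]
The first term tends to zero in distributions. The other two are our flux. Near an isolated two-valued flat front they vanish identically, for \emph{every} incompressible velocity.

We will show that the flux is only produced where three ranges of values meet, or where $\theta$ goes back and forth along lines. Each occurrence uses up a part of the total variation which is not available at the other scales. Hence the flux at scale $2^{-k}$ is at most $\eps_k$ times the size of $u$, with $\sum_k\eps_k<\infty$. At that scale the relevant size of $u$ is $\norm u_{L^k}$. Finally, \eqref{C} gives $\liminf_k\eps_k\norm u_{L^k}=0$.

That the perimeter controls the non-monotonicity of a set, summed over scales, is an idea of Cheeger--Kleiner--Naor \cite{CKN}. Lemma~\ref{L:sum} is an elementary version of it. The choice $p\sim|\log\ell|$ goes back to Yudovich. Test functions adapted to the solution are used in a different way in \cite{Huy}. For Theorem~\ref{T:sharp} we run Depauw's rotations \cite{Dep} at staggered times, a device also used in \cite{BCK}.

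\section{Tools}

Functions and sets on $\T^d$ are identified with periodic ones on $\R^d$. We set $Q_r(x):=x+[-r,r]^d$ and $Q_r:=Q_r(0)$. The density of $A$ in a cube $Q$ is $|A\cap Q|/|Q|$. In Sections~\ref{S:weak}--\ref{S:flux}, $C$ denotes constants which depend only on $d$. From the theory of $BV$ functions \cite{AFP} we only need
\begin{equation}\label{BV}
\int_{\T^d}|\theta(x+h)-\theta(x)|\,dx\le|h|\,|D\theta|,\qquad|D\theta|=\int_\R\Per(\{\theta>\lambda\})\,d\lambda .
\end{equation}

\subsection{Weak solutions}\label{S:weak}
To include diffusion, we allow for a term $\dv g$ in the equation. Throughout, $u,f,g\in L^1_{x,t}$, $\dv u=0$ and $\cL=\partial_t+u\cdot\nabla$.

\begin{definition}\label{D:weak}
A bounded Borel function $\theta$ on $\T^d\times[0,T]$ is a weak solution of
\begin{equation}\label{Tg}
\partial_t\theta+\dv(u\theta)=f+\dv g
\end{equation}
if, for every $\tau\in[0,T]$ and $\zeta\in C^1(\T^d\times[0,T])$,
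\begin{equation}\label{weak}
\Big[\int\theta\zeta\,dx\Big]_0^\tau=\int_0^\tau\!\!\int\big(\theta\,\cL\zeta+f\zeta-g\cdot\nabla\zeta\big)\,dx\,dt .
\end{equation}
\end{definition}

Every bounded distributional solution has such a representative, namely the one which is weakly$^*$ continuous in time. We call $\zeta$ \emph{admissible} if it is continuous, $\nabla\zeta\in L^\infty_{x,t}$ and $\partial_t\zeta\in L^1_{x,t}$. By mollification and dominated convergence, \eqref{weak} holds for admissible $\zeta$. Since $\dv u=0$, it also holds with $\theta=1$ and $f=0$, $g=0$.

\subsection{Non-monotonicity of sets}
We fix $N:=8\cdot4^d$, $R:=4N$, and a power of two $K\ge8dR$. Let $A\subset\R^d$ be a Borel set and $\chi:=\one_A$. Define
\[
n^A_r(x):=\fint_{Q_r}\Big(\sum_{i=-N}^{N-1}|\chi(x+(i+1)h)-\chi(x+ih)|-|\chi(x+Nh)-\chi(x-Nh)|\Big)\,dh .
\]
The integrand is non-negative by the triangle inequality. We also set
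\[
B^A_\ell(x):=\sum_{r\in\{\ell,\,2\ell,\,R\ell/2,\,K\ell\}}\Big(n^A_r(x)+\fint_{Q_{R\ell}(x)}n^A_r\Big).
\]
Both quantities are unchanged if $A$ is replaced by its complement.

\begin{lemma}\label{L:sum}
For every $A\subset\T^d$ of finite perimeter,
\[
\sum_{k\in\mathbb Z}2^k\int_{\T^d}B^A_{2^{-k}}\,dx\le C\Per(A).
\]
\end{lemma}

\begin{proof}
It is enough to prove the bound with $n^A$ in place of $B^A$. For $h\in Q_1$ put
\[
e_k(h):=2^k\int_{\T^d}|\chi(x+2^{-k}h)-\chi(x)|\,dx .
\]
By the triangle inequality and \eqref{BV}, $0\le e_{k-1}(h)\le e_k(h)\le\sqrt d\,\Per(A)$. Writing $2N=2^m$, we have
\[
2^k\int_{\T^d}n^A_{2^{-k}}\,dx=2^m\fint_{Q_1}\big(e_k(h)-e_{k-m}(h)\big)\,dh .
\]
The sum over $k$ telescopes, and it is at most $m2^m\sqrt d\,\Per(A)$.
\end{proof}

\begin{lemma}\label{L:min}
If $y\in A$ and $A$ has density at most $2/5$ in $Q_r(y)$, then $n_r^A(y)\ge2/5$.
\end{lemma}

\begin{proof}
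For at least $1/5$ of the vectors $h\in Q_r$, neither $y+h$ nor $y-h$ is in $A$. For such $h$ the terms $i=-1$ and $i=0$ add up to $2$. The remaining terms add up to at least $|\chi(y+Nh)-\chi(y-Nh)|$, because $\chi(y-h)=\chi(y+h)$. So the integrand is at least $2$.
\end{proof}

The next two lemmas are stated for $x=0$ and $\ell=1$. We write $W:=Q_R$ and $B^A:=B^A_1(0)$.

\begin{lemma}[Three phases]\label{L:three}
Let $F_1,F_2,F_3$ be a Borel partition of $\R^d$. Let each $\pi_j$ be either $\one_{F_j}(0)$ or $|W\cap F_j|$. Then $\pi_1\pi_2\pi_3\le C\,(B^{F_1}+B^{F_2}+B^{F_3})$.
\end{lemma}

\begin{proof}
One of the sets, say $F_1$, has density at most $1/3$ in $Q_K$. For $y\in W$, its density in $Q_K(y)$ is at most $\frac13+\frac{dR}{2K}\le\frac25$. By Lemma~\ref{L:min}, $\one_{F_1}\le3n_K^{F_1}$ everywhere in $W$. Hence $\pi_1\le CB^{F_1}$, while $\pi_2,\pi_3\le C$.
\end{proof}

\begin{lemma}[An almost pure cube]\label{L:pure}
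If $0\in A$, there is $z$ with $Q_1(z)\subset W$ and $|Q_1(z)\setminus A|\le CB^A$.
\end{lemma}

\begin{proof}
We may assume $B^A<2/5$, since otherwise $z=0$ works. By Lemma~\ref{L:min}, $A$ has density greater than $2/5$ in $Q_{R/2}$.

For $h\in Q_2$ and $|i|\le N$ we have $Q_{R/2}-ih\subset W$. Therefore
\[
\int_{Q_{R/2}}|\chi(z+h)-\chi(z)|\,dz\le\int_W|\chi(y+(i+1)h)-\chi(y+ih)|\,dy .
\]
We sum over $-N\le i<N$ and average in $h$. The right-hand side becomes at most $\int_W(1+n_2^A)\le2|W|$. Thus
\[
\fint_{Q_{R/2}}\fint_{Q_2}|\chi(z+h)-\chi(z)|\,dh\,dz\le\frac{2^d}N .
\]
For $z\in A$, the inner average is the density of $A^c$ in $Q_2(z)$. So there is $z\in A\cap Q_{R/2}$ for which this density is at most $\frac52\,2^d/N$.

If $y\in Q_1(z)$, then $Q_1(y)\subset Q_2(z)$, and $A^c$ has density at most $\frac52\,4^d/N<\frac25$ in $Q_1(y)$. Lemma~\ref{L:min}, applied to $A^c$, gives $\one_{A^c}\le3n_1^A$ on $Q_1(z)$. Integrating over $Q_1(z)\subset W$ concludes the proof.
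\end{proof}

\section{A flux which is summable over scales}\label{S:flux}

\subsection{Upper and lower envelopes}
In this subsection $\theta$ is a Borel function on $\T^d$ with $|\theta|\le H$. Let $E_\lambda:=\{\theta>\lambda\}$ and
\[
G_\ell(x):=H\int_{-H}^HB^{E_\lambda}_\ell(x)\,d\lambda+\iint_{-H<\lambda<\mu<H}B_\ell^{E_\lambda\setminus E_\mu}(x)\,d\lambda\,d\mu .
\]
For $\lambda<\mu$ we have $\Per(E_\lambda\setminus E_\mu)\le\Per(E_\lambda)+\Per(E_\mu)$. Hence Lemma~\ref{L:sum} and \eqref{BV} give
\begin{equation}\label{carleson}
\sum_{k\in\mathbb Z}2^k\int_{\T^d}G_{2^{-k}}\,dx\le CH\,|D\theta| .
\end{equation}
Given $x$, for all but countably many $\lambda$ the set $\{\theta=\lambda\}$ is negligible and does not contain $x$. It follows that $G_\ell(x)$ is the same for $\theta$ and $-\theta$.

Fix a smooth $\rho\ge0$, supported in $Q_1$, with $\int\rho=1$. Consider the set of kernels
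\[
\cK:=\Big\{\psi:\R^d\to[0,\infty)\ :\ \psi=0\text{ outside }W,\ \int\psi=1,\ \Lip\psi\le2\Lip\rho\Big\}.
\]
It is compact in $C^0$, and $\psi+|\nabla\psi|\le C$ for all $\psi\in\cK$. We define
\[
a_\ell(x):=\max_{\psi\in\cK}\int\theta(x+\ell y)\psi(y)\,dy,\qquad b_\ell(x):=\min_{\psi\in\cK}\int\theta(x+\ell y)\psi(y)\,dy .
\]
Clearly $|a_\ell|,|b_\ell|\le H$, and
\begin{equation}\label{omega}
\omega_\ell(x):=|\theta(x)-a_\ell(x)|+|\theta(x)-b_\ell(x)|\le C\fint_{Q_{R\ell}(x)}|\theta(x)-\theta(y)|\,dy .
\end{equation}
We optimize over all Lipschitz kernels, and not only over translates of $\rho$, because this controls $\theta$ on the whole support of an optimizer.

\begin{proposition}\label{P:point}
If $\psi\in\cK$ attains $a_\ell(x)$, then
\[
|\theta(x)-b_\ell(x)|\int_{\{\psi>0\}}|\theta(x+\ell y)-a_\ell(x)|\,dy\le CG_\ell(x).
\]
The same holds with $a_\ell$ and $b_\ell$ exchanged.
\end{proposition}

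\begin{proof}
The second statement is the first one for $-\theta$. After translating and rescaling, we assume $x=0$ and $\ell=1$, and we write $a,b,G$ for the values at $0$. Set $I:=\int_{\{\psi>0\}}|\theta-a|$.

\underline{\textsc{Step 1}}: For every $z$ with $Q_1(z)\subset W$,
\begin{equation}\label{I}
I\le C\int_{-H}^H|W\cap E_\mu|\,|Q_1(z)\setminus E_\mu|\,d\mu .
\end{equation}
Let $\rho_z:=\rho(\cdot-z)\in\cK$ and $c:=\int\theta\rho_z\le a$. For $\eps>0$ consider
\[
\psi^\eps:=(\psi-\eps)_++2\eps|W|\rho_z .
\]
Then $\int\psi^\eps\ge1+\eps|W|$ and $\Lip\psi^\eps\le2(1+\eps|W|)\Lip\rho$. So $\psi^\eps/\int\psi^\eps\in\cK$, and
\[
\int(\theta-a)\psi^\eps\le0=\int(\theta-a)\psi .
\]
Note that $\psi^\eps-\psi=-\min\{\psi,\eps\}+2\eps|W|\rho_z$. Dividing by $\eps$ and letting $\eps\to0$, we find
\[
\int_{\{\psi>0\}}(a-\theta)\le2|W|(a-c)=2|W|\int(\theta-c)\psi\le C\int_W(\theta-c)_+ .
\]
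Moreover $|\theta-a|=2(\theta-a)_++(a-\theta)$ and $(\theta-a)_+\le(\theta-c)_+$. With Jensen's inequality we obtain
\[
I\le C\int_W(\theta-c)_+\le C\int_W\int_{Q_1(z)}(\theta(y)-\theta(w))_+\,dw\,dy .
\]
By the layer cake formula, this is \eqref{I}.

\underline{\textsc{Step 2}}: The case $\theta(0)\ge b$. Here
\[
\theta(0)-b\le C\int_W(\theta(0)-\theta)_+=C\int_{-H}^{\theta(0)}|W\setminus E_\lambda|\,d\lambda .
\]
Fix $\lambda<\theta(0)$. Since $0\in E_\lambda$, Lemma~\ref{L:pure} provides $z$ with $|Q_1(z)\setminus E_\lambda|\le CB^{E_\lambda}$. The sets $E_\mu$ are nested, so for every $\mu$
\[
|Q_1(z)\setminus E_\mu|\le CB^{E_\lambda}+\one_{\{\mu>\lambda\}}|W\cap(E_\lambda\setminus E_\mu)| .
\]
Using \eqref{I} with this $z$ gives
\[
|W\setminus E_\lambda|\,I\le CHB^{E_\lambda}+C\int_\lambda^H|W\setminus E_\lambda|\,|W\cap(E_\lambda\setminus E_\mu)|\,|W\cap E_\mu|\,d\mu .
\]
By Lemma~\ref{L:three}, the last integrand is at most $C(B^{E_\lambda}+B^{E_\lambda\setminus E_\mu}+B^{E_\mu})$. Integrating in $\lambda$, we get $(\theta(0)-b)I\le CG$.

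\underline{\textsc{Step 3}}: The case $\theta(0)<b$. By \eqref{I},
\[
I\le C\int_{-H}^H|W\cap E_\mu|\,|W\setminus E_\mu|\,d\mu .
\]
On the other hand, for any $z$ with $Q_1(z)\subset W$,
\begin{equation}\label{b}
b-\theta(0)\le\int(\theta-\theta(0))\rho_z\le C\int_{\theta(0)}^H|Q_1(z)\cap E_\lambda|\,d\lambda .
\end{equation}
If $\mu<\theta(0)$, we take $z=0$. Since $0\in E_\mu\setminus E_\lambda$ for $\lambda\ge\theta(0)$,
\[
|W\setminus E_\mu|\,(b-\theta(0))\le C\int_{\theta(0)}^H|W\setminus E_\mu|\,\one_{E_\mu\setminus E_\lambda}(0)\,|W\cap E_\lambda|\,d\lambda .
\]
If $\mu\ge\theta(0)$, Lemma~\ref{L:pure} applied to $E_\mu^c$ provides $z$ with $|Q_1(z)\cap E_\mu|\le CB^{E_\mu}$. Then
\[
|Q_1(z)\cap E_\lambda|\le CB^{E_\mu}+\one_{\{\lambda<\mu\}}|W\cap(E_\lambda\setminus E_\mu)| .
\]
Since $0\notin E_\lambda$ for $\lambda\ge\theta(0)$, \eqref{b} gives
\[
|W\cap E_\mu|\,(b-\theta(0))\le CHB^{E_\mu}+C\int_{\theta(0)}^\mu\one_{E_\lambda^c}(0)\,|W\cap(E_\lambda\setminus E_\mu)|\,|W\cap E_\mu|\,d\lambda .
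\]
In both cases Lemma~\ref{L:three} applies to the triple product. Integrating in $\mu$, we get $(b-\theta(0))I\le CG$.
\end{proof}

\subsection{The energy identity}
Let now $\theta$ be a weak solution of \eqref{Tg} with $|\theta|\le H$ and
\[
V:=\int_0^T|D\theta(t)|\,dt<\infty .
\]
We define $a_\ell,b_\ell,\omega_\ell,G_\ell$ at each time, and we let $|f|_\ell(x,t)$ be the average of $|f(\cdot,t)|$ on $Q_{R\ell}(x)$. For $k\ge1$ we set
\[
U_k:=4\big(1+\norm u_{L^k_{x,t}}\big),\qquad\eps_k:=2^k\int_0^T\!\!\int G_{2^{-k}}\,dx\,dt+2^{-k}H^2 .
\]
By \eqref{carleson},
\begin{equation}\label{eps}
\sum_{k\ge1}\eps_k\le CH(V+H).
\end{equation}

\begin{proposition}\label{P:flux}
Let $\ell=2^{-k}$, $a=a_\ell$ and $b=b_\ell$. The functions $a,b$ are admissible, and $|\nabla a|+|\nabla b|\le CH/\ell$. If $U_k<\infty$, the flux $\Pi_\ell:=(\theta-b)\cL a+(\theta-a)\cL b$ satisfies
\begin{equation}\label{flux}
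\norm{\Pi_\ell}_{L^1_{x,t}}\le C\Big(U_k\eps_k+\frac H\ell\norm g_{L^1_{x,t}}+\int_0^T\!\!\int\omega_\ell\,|f|_\ell\,dx\,dt\Big).
\end{equation}
\end{proposition}

\begin{proof}
By symmetry, we only consider $a$ and $(\theta-b)\cL a$. For $\psi\in\cK$ let
\[
F_\psi(x,t):=\int\theta(x+\ell y,t)\psi(y)\,dy .
\]
This function is $C^1$ in $x$. By \eqref{weak} it is absolutely continuous in $t$. Its derivatives are
\[
\nabla F_\psi=-\frac1\ell\int\theta\,\nabla\psi\,dy,\qquad\partial_tF_\psi=\int\Big(\frac1\ell(\theta u-g)\cdot\nabla\psi+f\psi\Big)dy,
\]
where $\theta,u,f,g$ are evaluated at $(x+\ell y,t)$. The second formula holds for all $x$ and all $\psi$ at every Lebesgue point of $t\mapsto(\theta u-g,f)(t)\in L^1(\T^d)$.

In particular $|\nabla F_\psi|\le CH/\ell$, and $|\partial_tF_\psi|$ is bounded by an integrable function of $t$ which does not depend on $x$ or $\psi$. Both bounds pass to $a=\max_\psi F_\psi$, which is therefore admissible.

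For a.e.\ $(x,t)$, the time $t$ is a Lebesgue point as above, $\dv u(t)=0$, and $a$ is differentiable separately in $x$ and in $t$. Fix such a point and a maximizer $\psi$. Since $a-F_\psi\ge0$ vanishes there, $a$ and $F_\psi$ have the same derivatives at this point. Using $\int\nabla\psi\,dy=0$ and $\int u(x+\ell y)\cdot\nabla\psi\,dy=0$, and omitting $t$, we get
\begin{align*}
\cL a(x)&=\frac1\ell\int\big(\theta(x+\ell y)-a(x)\big)\big(u(x+\ell y)-u(x)\big)\cdot\nabla\psi(y)\,dy\\
&\quad+\int\Big(f(x+\ell y)\psi(y)-\frac1\ell\,g(x+\ell y)\cdot\nabla\psi(y)\Big)dy .
\end{align*}
Let $w:=(|u|-U_k)_+$, so that $|u(x+\ell y)-u(x)|\le2U_k+w(x+\ell y)+w(x)$. Recall that $\nabla\psi=0$ a.e.\ on $\{\psi=0\}$. Proposition~\ref{P:point} then gives, at the point $x$,
\[
|\theta-b|\,|\cL a|\le\frac C\ell\Big(U_kG_\ell+H^2w+\fint_{Q_{R\ell}(x)}\big(H^2w+H|g|\big)\Big)+C\omega_\ell\,|f|_\ell .
\]
We integrate in $(x,t)$. Since $\norm w_{L^1_{x,t}}\le U_k^{1-k}\norm u_{L^k_{x,t}}^k\le4^{-k}U_k$, this proves \eqref{flux}.
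\end{proof}

For $\tau\in[0,T]$ and $\varphi\in C^1(\T^d\times[0,T])$ define the energy defect
\[
\cD(\varphi):=\int_0^\tau\!\!\int\big(\theta^2\cL\varphi+2f\theta\varphi\big)\,dx\,dt-\Big[\int\theta^2\varphi\,dx\Big]_0^\tau .
\]

\begin{lemma}\label{L:id}
Let $a=a_\ell$, $b=b_\ell$ and $P_\ell:=(\theta-a)(\theta-b)$. Then
\begin{equation}\label{id}
\begin{split}
\cD(\varphi)&=\int_0^\tau\!\!\int\Big(P_\ell\,\cL\varphi+f\varphi\,(2\theta-a-b)+g\cdot\nabla\big((a+b)\varphi\big)-\varphi\,\Pi_\ell\Big)dx\,dt\\
&\quad-\Big[\int P_\ell\,\varphi\,dx\Big]_0^\tau .
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Write $\theta^2=P_\ell+(a+b)\theta-ab$. Using $(a+b)\varphi$ in \eqref{weak} gives
\[
\iint(a+b)\theta\,\cL\varphi-\Big[\int(a+b)\theta\varphi\Big]_0^\tau=-\iint\Big(\varphi\theta\,\cL(a+b)+f(a+b)\varphi-g\cdot\nabla\big((a+b)\varphi\big)\Big).
\]
Using $ab\varphi$ in \eqref{weak}, for the constant solution, gives
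\[
\iint ab\,\cL\varphi-\Big[\int ab\,\varphi\Big]_0^\tau=-\iint\varphi\,(a\,\cL b+b\,\cL a).
\]
Inserting these two identities in the definition of $\cD(\varphi)$ yields \eqref{id}.
\end{proof}

\section{Renormalization and dissipation}

\begin{proof}[Proof of Theorem \ref{T:main}]
We use the notation of Section~\ref{S:flux} with $g=0$ and $\ell=2^{-k}$. If $u\ne0$, the norms $\norm u_{L^k}$ are bounded away from zero. So \eqref{C} gives $\sum_k1/U_k=\infty$, which is also true for $u=0$. In particular every $U_k$ is finite.

By \eqref{omega} and the Lebesgue differentiation theorem, at every time $\omega_\ell\to0$ a.e.\ in $x$. Also $\omega_\ell\le4H$, $|P_\ell|\le2H\omega_\ell$ and $|f|_\ell\to|f|$ in $L^1_{x,t}$. By dominated convergence, all terms in \eqref{id} other than the one with $\Pi_\ell$ tend to zero, and so does the last term in \eqref{flux}. Therefore
\[
|\cD(\varphi)|\le C\norm\varphi_{L^\infty}\liminf_{k\to\infty}U_k\eps_k .
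\]
If the right-hand side were positive, we would have $1/U_k\lesssim\eps_k$ for large $k$. This contradicts \eqref{eps}. Hence $\cD(\varphi)=0$ for all $\varphi$ and $\tau$, that is, $\theta^2$ is a weak solution with source $2\theta f$.

The class \eqref{class} is an algebra. By polarization, if $\theta_1,\theta_2$ are solutions in this class with sources $f_1,f_2$, then $\theta_1\theta_2$ is a solution with source $\theta_1f_2+\theta_2f_1$. By induction, \eqref{ren} holds for polynomials. These are dense in $C^1([-H,H])$, so \eqref{ren} holds in general.

Finally, $t\mapsto\norm{\theta(t)}_{L^2}$ is continuous, and together with weak continuity this gives $\theta\in C([0,T];L^2)$. The difference of two solutions with the same data is in the class \eqref{class}, and it has zero source and zero initial datum. Its $L^2$ norm is conserved, so it vanishes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:SQG}]
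A smooth $0$-homogeneous multiplier is a Calder\'on--Zygmund operator. Its norm on $L^p(\T^d)$ is therefore $O(p)$ for $p\ge2$, see \cite{Stein}. Hence $\norm u_{L^p_{x,t}}\lesssim p\norm\theta_{L^\infty}$, and \eqref{C} holds. We apply Theorem~\ref{T:main} and test \eqref{ren} with $1$. The case of continuous $\beta$ follows by uniform approximation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:visc}]
Here constants may also depend on $T$. We take $f=0$, $g=\kappa\nabla\theta$, $\tau=T$ and $\varphi=1-t/T$. Since $\partial_t\theta\in L^2_tH^{-1}_x$, the energy equality holds. Thus
\[
\cD(\varphi)=2\kappa\int_0^T\!\!\int\varphi\,|\nabla\theta|^2\,dx\,dt\ge\kappa\int_0^{T/2}\!\!\int|\nabla\theta|^2\,dx\,dt=:\mathcal E .
\]
By \eqref{omega} and \eqref{BV}, $\int|P_\ell(t)|\,dx\le CH\ell\,|D\theta(t)|$. Moreover $\norm g_{L^1_{x,t}}=\kappa V$ and $\varphi(T)=0$. So \eqref{id} and \eqref{flux} give, for each $k$ with $U_k<\infty$,
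\[
\mathcal E\le C\Big(U_k\eps_k+2^{-k}H\big(V+|D\theta(0)|\big)+2^k\kappa HV\Big).
\]
We divide by $U_k\ge1$ and sum over $1\le k\le\log_2(1/\kappa)$. Indices with $U_k=\infty$ contribute nothing. In this range $\sum_k2^k\kappa\le2$, so \eqref{eps} yields
\[
\mathcal E\sum_k\frac1{U_k}\le CH\big(H+V+|D\theta(0)|\big).\qedhere
\]
\end{proof}

\section{Sharpness of the threshold}

\begin{proof}[Proof of Theorem \ref{T:sharp}]
It suffices to treat $d=2$, since we can add dummy variables. By rescaling time we may take $T=3$, and we may assume $\Theta(1)=1$. We construct a solution with $|\theta(0)|=1$ and $\theta(3)=0$. The pair $\big(-u(3-t),\theta(3-t)\big)$ then proves the theorem.

\underline{\textsc{Step 1}}: Speeds and time scales. For $k\ge0$ let
\[
\sigma_k:=\inf_{p\in\N}\Theta(p)\,2^{k/(2p)} .
\]
Then $\sigma_0=1$ and $\sigma_k\le\sigma_{k+1}\le\sqrt2\,\sigma_k$. Grouping the values $2^j\le p<2^{j+1}$ and using Cauchy's condensation test, we get
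\[
\sum_{k\ge0}\frac1{\sigma_k}\le\sum_{j\ge0}\frac1{\Theta(2^j)}\sum_{k\ge0}2^{-k/2^{j+2}}\le C\sum_{j\ge0}\frac{2^j}{\Theta(2^j)}<\infty .
\]
Let $v_k$ be the largest power of two not exceeding $\sigma_k$, and let $\tau_k:=2^{-k}/v_k$. Then $\sum_k1/v_k<\infty$, $\tau_0=1$, and $q_k:=\tau_k/\tau_{k+1}\in\{2,4\}$.

\underline{\textsc{Step 2}}: The basic move. On $S:=[0,1]^2$, let $\theta^*$ be $1$ on the left half and $-1$ on the right half. In the coordinates $y=(4x_1-2,\,2x_2-1)$, the rectangle $[\frac14,\frac34]\times[0,1]$ is $\{|y|_\infty\le1\}$. In these coordinates consider the field
\[
2\nabla_y^\perp\min\{|y|_\infty^2,1\}.
\]
It is bounded, divergence-free, and zero outside the rectangle. Its flow runs along the squares $\{|y|_\infty=r\}$ and makes half a turn in unit time.

Inside the rectangle the flow commutes with dilations and with $y\mapsto-y$. Hence the interface of $\theta^*$ remains a segment through the centre. The transported function is a weak solution with values $\pm1$ and zero mean. Its extension by zero outside $S$ has total variation bounded by an absolute constant.

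At time $1$, the values $(1,1,-1,-1)$ on the four vertical strips of width $1/4$ have become $(1,-1,1,-1)$. Thus each of the four dyadic subsquares carries a rescaled copy of $\theta^*$. For a dyadic square $Q$ of side $2^{-k}$, \emph{the move in $Q$} is this evolution rescaled to $Q$ and to a time interval of length $\tau_k$. Its velocity is bounded by $Cv_k$.

\underline{\textsc{Step 3}}: The schedule. We give each square $Q$ of side $2^{-k}$ a label $j(Q)\in\{0,\dots,1/\tau_k-1\}$. Set $j(S):=0$. The four children of $Q$ receive the labels $q_kj(Q)+i$, where each $i\in\{0,\dots,q_k-1\}$ is used $4/q_k$ times. By induction, the squares of side $2^{-k}$ with a given label have total area $\tau_k$.

The move in $Q$ starts at time
\[
s(Q):=j(Q)\,\tau_k+\tau_0+\dots+\tau_{k-1}<3 .
\]
If $Q'$ is a child of $Q$, then $s(Q')=s(Q)+\tau_k+i\tau_{k+1}$, and so
\begin{equation}\label{sched}
s(Q)+\tau_k\le s(Q')<s(Q)+2\tau_k .
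\end{equation}
We say that $Q$ is \emph{alive} from the end of the move in its parent, included, to the end of its own move, excluded. The square $S$ is alive on $[0,1)$. By \eqref{sched}, the squares which are alive at a given time have disjoint interiors.

In a square which is alive, we let $u=0$ and let $\theta$ be the rescaled $\theta^*$ until the move starts. After that, $(u,\theta)$ is given by the move. Outside the squares which are alive, we set $u=0$ and $\theta=0$. Then $\dv u=0$, $|\theta|\le1$, $\theta(0)=\theta^*$ and $\theta(3)=0$.

\underline{\textsc{Step 4}}: The bounds. Suppose that $Q$ has side $2^{-k}$, with $k\ge1$, and is alive at time $t$. By \eqref{sched},
\[
t-\tau_k<s(Q)<t+\tau_{k-1}\le t+4\tau_k .
\]
This leaves at most five possible labels. So the squares of side $2^{-k}$ which are alive at time $t$ have total area at most $5\tau_k$, and this is also true for $k=0$. There are at most $5\tau_k4^k$ of them, and each contributes at most $C2^{-k}$ to the total variation. Hence
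\[
|D\theta(t)|\le C\sum_k2^k\tau_k=C\sum_k\frac1{v_k}<\infty .
\]
Since $\tau_k\le2^{-k}$ and $v_k\le\Theta(p)2^{k/(2p)}$, we also have
\[
\norm{u(t)}_{L^p}^p\le5\sum_k\tau_k(Cv_k)^p\le5\,(C\Theta(p))^p\sum_k2^{-k/2}.
\]

\underline{\textsc{Step 5}}: The equation. Let $(u^n,\theta^n)$ be obtained by performing only the moves in squares of side larger than $2^{-n}$, and leaving the resulting pattern at rest. There are finitely many such moves, so $\theta^n$ is a weak solution with velocity $u^n$.

We have $\theta^n=\theta$ wherever $u^n\neq0$. Thus $u^n\theta^n=u^n\theta\to u\theta$ in $L^1_{x,t}$. At every time, $\theta^n-\theta$ is bounded by $2$ and has zero mean on each dyadic square of side $2^{-n}$. So $\theta^n(t)\rightharpoonup\theta(t)$ weakly$^*$ for every $t$. Passing to the limit in \eqref{weak} shows that $\theta$ is a weak solution with velocity $u$.
\end{proof}

\end{document}
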